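\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,latexsym}

\title{Deift--Killip theorem for periodic multichannel operators \\ under a sharp locality condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{defini}[theo]{Definition}
\newtheorem{proposi}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\newcommand{\CM}{{\mathbb C}}
\newcommand{\NM}{{\mathbb N}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\DM}{{\mathbb D}}
\newcommand{\Hs}{{\mathsf H}}
\newcommand{\Bb}{{\cal B}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Ll}{{\cal L}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Uu}{{\cal U}}
\newcommand{\one}{{\bf 1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Wind}{Wind}
\DeclareMathOperator{\re}{Re}
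\DeclareMathOperator{\im}{Im}

\begin{document}

\maketitle

\begin{abstract}
The absolutely continuous part of a periodic matrix-valued operator on the discrete line is shown to be invariant, multiplicity included, under every self-adjoint perturbation satisfying $\sum_{n,m}w(|n-m|)\|V(n,m)\|^2<\infty$ for a nondecreasing weight with $\sum_n 1/w(n)<\infty$. For every other nondecreasing weight, such a perturbation can make the spectrum pure point. In particular, the Deift--Killip theorem holds with full multiplicity for all square-summable potentials on discrete strips. The same is proved for bounded square-integrable potentials on waveguides. The argument rests on a transmission determinant at complex energies, built from a Volterra-type resolvent, and on a winding number that counts the open channels.
\end{abstract}

\section{Introduction}

The subject of this paper is the absolutely continuous (a.c.) spectrum of $H=H_0+V$ on $\ell^2(\ZM,\CM^L)$, $L\in\NM$. The free operator is translation invariant,
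\begin{equation}\label{H0}
H_0\psi(n)=\sum_{m\in\ZM}T(n-m)\psi(m),\qquad T(-n)=T(n)^*\in\CM^{L\times L},
\end{equation}
with $\|T(n)\|$ decaying exponentially. After grouping sites into cells, this covers all periodic operators of finite range, such as periodic block Jacobi matrices and Laplacians on strips and tubes. The bands of $H_0$ may overlap in any way. At a given energy there are then open channels with different velocities, as well as closed ones.

The perturbation $V$ is a self-adjoint Hilbert--Schmidt operator with entries $V(n,m)\in\CM^{L\times L}$. By the Weyl--von Neumann theorem, some further hypothesis is needed to retain any a.c.\ spectrum. The one used here concerns only the decay away from the diagonal. Let $\Ll^1$ and $\Ll^2$ be the trace class and the Hilbert--Schmidt class, with norms $\|\cdot\|_1$ and $\|\cdot\|_2$.

\begin{defini}\label{def-norm}
For $j\geq0$, let $V_j$ consist of those entries of $V$ for which $2^j\leq 1+|n-m|<2^{j+1}$, and set
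$$
\|V\|_*=\sum_{j\geq0}2^{j/2}\|V_j\|_2 .
$$
The same definition is used for integral operators on $L^2(\RM,\CM^L)$, with real $n,m$.
\end{defini}

The multiplicity function of the a.c.\ part of a self-adjoint operator $H$ is denoted by $m_H$. It determines that part up to unitary equivalence.

\begin{theo}\label{theo-main}
If $V=V^*$ and $\|V\|_*<\infty$, then $m_{H_0+V}=m_{H_0}$ almost everywhere. In particular, this holds for every matrix potential with $\sum_n\|V(n)\|^2<\infty$ and for every Hilbert--Schmidt band matrix.
\end{theo}

The half-line version follows, because cutting $H_0$ at the origin is a trace class perturbation and all multiplicities are finite. The next result identifies the exact amount of locality that is required.

\begin{theo}\label{theo-sharp}
Let $w:\NM_0\to[1,\infty)$ be nondecreasing, and put $\|V\|_w^2=\sum_{n,m}w(|n-m|)\|V(n,m)\|_2^2$.

\vspace{.1cm}

\noindent {\rm (i)} If $\sum_n1/w(n)<\infty$, then $m_{H_0+V}=m_{H_0}$ almost everywhere for all $V=V^*$ with $\|V\|_w<\infty$.

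\vspace{.1cm}

\noindent {\rm (ii)} If $\sum_n1/w(n)=\infty$ and $H_0\psi(n)=\psi(n+1)+\psi(n-1)$ on $\ell^2(\ZM)$, then there are real symmetric $V$ with arbitrarily small $\|V\|_w$ for which $H_0+V$ has an orthonormal basis of finitely supported eigenvectors.
\end{theo}

Thus $w(n)=(1+n)^s$ is admissible exactly when $s>1$. The method applies in the continuum as well.

\begin{theo}\label{theo-guide}
Let $\Oo\subset\RM^d$ be bounded and open, with Dirichlet eigenvalues $\mu_1\leq\mu_2\leq\dots$. Let $H_0=-\Delta$ on $\RM\times\Oo$ with Dirichlet boundary conditions, and let $V\in L^2\cap L^\infty(\RM\times\Oo)$ be real. Then $m_{H_0+V}(E)=2\,\#\{j:\mu_j<E\}$ for almost every $E$.
\end{theo}

No claim is made about wave operators or about embedded singular spectrum, which can occur already for scalar square-summable potentials.

\vspace{.2cm}

The proof uses a transmission determinant at complex energies, as does the work of Ballesteros, Franco C\'ordova, Naumkin and Schulz-Baldes on Levinson's theorem \cite{BFNS}. There, spectral information is extracted from the inverse transmission matrix $M^z$ by means of three facts. Its determinant is analytic at complex energies, since the Jost solutions solve Volterra equations. Current conservation, $(M^z)^*M^z=\one+(N^z)^*N^z$, ties it to reflection. Finally, the argument principle produces an integer. Our perturbations are neither summable nor local, so Jost solutions are not at our disposal, but each fact has an operator analogue here. Current conservation corresponds to Lemma~\ref{lem-current}. Analyticity corresponds to a bound on the Laplacian of the logarithm of a determinant (Propositions~\ref{prop-Lap} and \ref{prop-key}), which is the main new step. The argument principle corresponds to Proposition~\ref{prop-wind}, which counts open channels instead of bound states.

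\vspace{.2cm}

Let us place these results in the literature. Deift and Killip \cite{DK} proved that scalar $L^2$ potentials preserve the a.c.\ spectrum of the free operator in one dimension, and Killip \cite{Kil} treated scalar periodic backgrounds. Sum rules are available for Jacobi matrices \cite{KS}, for block Jacobi matrices whose channels all have the same band \cite{DKS}, and for finite gap backgrounds \cite{Yud}. Matrix potentials with a single threshold were handled by Molchanov and Vainberg \cite{MV}. In several dimensions, Simon's $L^2$ conjecture has recently been disproved \cite{BY}. For the intermediate case of several thresholds, Denisov \cite{Den} obtained a.c.\ spectrum on a continuous strip between the first two thresholds and raised the case of the remaining energies; see also \cite{Den2} for the presence of a.c.\ spectrum with operator-valued potentials. On discrete strips, \emph{random} square-summable potentials were treated by Froese, Hasler and Spitzer \cite{FHS} and by Gonz\'alez and Sadel \cite{GS}, and criteria for the multiplicity are given in \cite{BST}. It is reported in \cite{FHS} that a deterministic result was announced in \cite{MV} but had not appeared, and we know of no proof of it. Gesztesy, Pushnitski and Simon \cite{GPS} asked for general conditions under which a Hilbert--Schmidt perturbation preserves the a.c.\ spectrum. Theorems~\ref{theo-main} and \ref{theo-sharp} give a sharp such condition for periodic backgrounds in one dimension.

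Several classical devices enter the proof. The deformation in Section~\ref{sec-deform} adapts Mourre's differential inequality \cite{Mou,ABG} to a commutator without a sign. Comparing a harmonic function at $z$ with the size of the perturbation on the length scale $1/\im z$ is in the spirit of Bessonov and Denisov \cite{BD}. The trace argument in Proposition~\ref{prop-wind} goes back to Helton and Howe \cite{HH}. Proposition~\ref{prop-upper} follows the commutator bounds of Putnam \cite{Put} and Voiculescu \cite{Voi}, and Lemma~\ref{lem-closed} is a variant of a theorem in \cite{Den}.

\vspace{.2cm}

Section~\ref{sec-chiral} introduces a model with only open channels. Section~\ref{sec-det} studies its transmission determinant and shows that reflection is small at most energies. Section~\ref{sec-open} computes the multiplicity for the model, and Section~\ref{sec-closed} removes the closed channels. The three theorems are proved in Section~\ref{sec-proofs}. Standard results are stated in the Appendix.

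\section{Chiral systems}\label{sec-chiral}

\subsection{The model}

Let $X$ be the position operator on the real line and $D=-\imath\,\partial_x$. For scalar $\chi$ and matrix-valued $g,g_1,g_2$, with the Hilbert--Schmidt norm on matrices, one has
\begin{equation}\label{HS}
\|\chi(X)g(D)\|_2=\frac{\|\chi\|_{L^2}\|g\|_{L^2}}{\sqrt{2\pi}},\qquad
\|g_1(D)\chi(X)g_2(D)\|_1\leq\frac{\|g_1\|_{L^2}\|\chi\|_{L^1}\|g_2\|_{L^2}}{2\pi}.
\end{equation}

\begin{defini}\label{def-chiral}
A chiral system with $N$ channels is an operator $\Hs=\Hs_0+W$ on $L^2(\RM,\CM^N)$ with the following properties.

\vspace{.1cm}

\noindent {\rm (a)} $\Hs_0=h(D)$ for a real diagonal matrix function $h={\rm diag}(h_1,\dots,h_N)$. There is a constant diagonal matrix $J$ with entries $\pm1$ such that $q(k)=h(k)-Jk$ is smooth and compactly supported, and $c_0\leq Jh'(k)\leq c_1$ for constants $0<c_0\leq1\leq c_1$.

\vspace{.1cm}

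\noindent {\rm (b)} $W=b(D)Yb(D)^*$, where $b\in C_c^\infty(\RM,\CM^{N\times L})$ for some $L$, and $Y$ is a self-adjoint integral operator on $L^2(\RM,\CM^L)$ with $\|Y\|_*<\infty$.
\end{defini}

The matrix $J$ records the direction of motion. It commutes with $\Hs_0$ and $X$, and $\Dom(\Hs)=\Dom(D)$. Let $\tau_tB=e^{-\imath tX}Be^{\imath tX}$, so that $\tau_tg(D)=g(D+t)$. The size of $W$ is measured by
$$
\omega(t)=\sup_{|s|\leq t}\|\tau_sW-W\|_2,\qquad
\epsilon(W)=\|W\|_2+\int_0^1\omega(t)\,t^{-3/2}\,dt .
$$

\begin{lemma}\label{lem-W}
{\rm (i)} One has $\epsilon(W)<\infty$, and there are $W'$ of the form {\rm (b)} with $W-W'\in\Ll^1$ and arbitrarily small $\epsilon(W')$.

\noindent {\rm (ii)} Let $\chi$ be smooth with compactly supported derivative, and $\chi_n=\chi(X/n)$. Then $[W,\chi_n]\in\Ll^1$ for all $n\geq1$, and $\|[W,\chi_n]\|_1\to0$ as $n\to\infty$.
\end{lemma}

\noindent {\bf Proof.} In this proof the constants depend on $b$ and $\chi$. The kernel of $\tau_tY$ is $e^{-\imath t(x-x')}Y(x,x')$ and $b$ is Lipschitz. Hence $\omega(t)\leq C\sum_j\min(1,2^jt)\|Y_j\|_2$ for $t\leq1$, and integration gives $\epsilon(W)\leq C\|Y\|_*$. Let $\Pi_r$ be the indicator function of $|X|\leq r$. Then $\|Y-\Pi_rY\Pi_r\|_*\to0$ as $r\to\infty$, while $b(D)\Pi_rY\Pi_rb(D)^*\in\Ll^1$ by \eqref{HS}. This proves (i). For (ii), write
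$$
[W,\chi_n]=[b(D),\chi_n]Yb(D)^*+b(D)Y[b(D)^*,\chi_n]+\sum_jb(D)[Y_j,\chi_n]b(D)^* .
$$
The operator $b(D)$ is a convolution with a Schwartz function, and $\int|\chi(\frac{x+t}{n})-\chi(\frac xn)|^2dx\leq Ct^2/n$. Thus $\|[b(D),\chi_n]\|_2\leq Cn^{-1/2}$, and likewise for $b(D)^*$, which settles the first two terms. The kernel of $[Y_j,\chi_n]$ vanishes for $|x|>C(n+2^j)$, and $\|[Y_j,\chi_n]\|_2\leq C\min(1,2^j/n)\|Y_j\|_2$. By \eqref{HS},
$$
\|b(D)[Y_j,\chi_n]\|_1\leq C(n+2^j)^{1/2}\min(1,2^j/n)\|Y_j\|_2\leq C\min(1,2^j/n)^{1/2}\,2^{j/2}\|Y_j\|_2 .
$$
The sum over $j$ is finite and tends to $0$ by dominated convergence.
\hfill $\Box$

\vspace{.2cm}

From here to the end of Section~\ref{sec-det}, the constants $c,C>0$ depend only on $h$.

\subsection{Volterra resolvent}

For $z=E+\imath y$ in the upper half-plane $\CM_+$, set
\begin{equation}\label{defAK}
R_z=(\Hs-z)^{-1},\qquad A_z=\Hs-E-\imath yJ,\qquad K_z=y\,R_z^*\,\imath[J,W]\,R_z .
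\end{equation}
The operator $K_z$ is self-adjoint and Hilbert--Schmidt. The commutator $[J,W]$ selects the part of $W$ that reverses the direction of motion. When $A_z$ has a bounded inverse, we call $G_z=A_z^{-1}$ the Volterra resolvent. The name is explained by the case $\Hs=JD$, in which the kernel of $G_z$ vanishes on one side of the diagonal in all channels.

\begin{lemma}\label{lem-current}
For $\psi\in\Dom(\Hs)$ and $\xi=(\Hs-z)\psi$,
\begin{equation}\label{current}
\|A_z\psi\|^2=\langle\xi,(\one+K_z)\xi\rangle,\qquad \|A_z^*\psi\|^2=\langle\xi,(\one-K_z)\xi\rangle .
\end{equation}
If $\|K_z\|<1$, then $G_z$ exists and
\begin{equation}\label{Gbound}
\max\big\{\|(\Hs-z)G_z\|,\|(\Hs-z)G_z^*\|\big\}\leq(1-\|K_z\|)^{-1/2}.
\end{equation}
\end{lemma}

\noindent {\bf Proof.} Since $J^2=\one$ and $[J,\Hs]=[J,W]$,
$$
\|(\Hs-E\mp\imath yJ)\psi\|^2=\|(\Hs-E)\psi\|^2+y^2\|\psi\|^2\pm y\langle\psi,\imath[J,W]\psi\rangle ,
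$$
which is \eqref{current}. If $\|K_z\|<1$, the closed operator $A_z$ and its adjoint are both bounded below. Hence $A_z$ is invertible, and \eqref{Gbound} follows from \eqref{current}.
\hfill $\Box$

\section{Transmission determinant}\label{sec-det}

\subsection{The Laplacian of its logarithm}

\begin{defini}\label{def-u}
On the open set $\{z\in\CM_+:\|K_z\|<1\}$, let
$$
u(z)=-\log{\det}_2(\one+K_z)=\Tr\big(K_z-\log(\one+K_z)\big).
$$
\end{defini}

This function is continuous, and
\begin{equation}\label{ucomp}
\tfrac14\|K_z\|_2^2\leq u(z)\leq\|K_z\|_2^2\qquad\mbox{if }\|K_z\|\leq\tfrac12 .
\end{equation}

\begin{rem}
{\rm By \eqref{current}, $\one+K_z=(A_zR_z)^*(A_zR_z)$, so that formally $e^{u/2}=|\det(\Hs-z)/\det A_z|$. For $\Hs_0=JD$ and a local potential the denominator is a Volterra determinant and does not feel the potential. In this sense $e^{u/2}$ corresponds to $|\det M^z|$ in \cite{BFNS}. The correspondence is not used in the proofs.}
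\hfill $\diamond$
\end{rem}

\begin{proposi}\label{prop-Lap}
On $\{\|K_z\|<1\}$ one has, in the sense of distributions,
$$
\Delta u=-\re\Tr\big([J,G_z]^2\big).
$$
\end{proposi}

\noindent {\bf Proof.} Note that $[J,G_z]=-G_z[J,W]G_z\in\Ll^2$. Let us first prove the formula when $\Hs$ and $J$ are Hermitian matrices with $J^2=\one$, and $K_z$ is defined with $[J,\Hs]$ in place of $[J,W]$. Then $\Tr K_z=0$, because $R_zR_z^*$ commutes with $\Hs$. By \eqref{current},
$$
u(z)=2\log|\det(\Hs-z)|-2\log|\det A_z| ,
$$
and the first term is harmonic. With $P_\pm=\frac12(\one\pm J)$ one has $A_z=\Hs-zP_+-\overline zP_-$, so that $\partial_{\overline z}\partial_z\log\det A_z=-\Tr(G_zP_-G_zP_+)$. Therefore $\Delta u=8\re\Tr(G_zP_-G_zP_+)$. This is the claim, as $[J,G_z]=2(P_+G_zP_--P_-G_zP_+)$.

In general, choose increasing finite-dimensional $J$-invariant subspaces whose union is a core for $\Hs$, with orthogonal projections $\Pi_n$. Let $K_{n,z}$ and $G_{n,z}$ belong to $\Hs_n=\Pi_n\Hs\Pi_n$, for which the formula has just been proved. Then $\Hs_n\to\Hs$ on the core, hence in the strong resolvent sense, and $[J,\Hs_n]=\Pi_n[J,W]\Pi_n\to[J,W]$ in $\Ll^2$. Thus $K_{n,z}\to K_z$ in $\Ll^2$, locally uniformly in $z$ by equicontinuity. On compact subsets of $\{\|K_z\|<1\}$, the $G_{n,z}$ with large $n$ are uniformly bounded by \eqref{Gbound}. The convergence on the core then shows that $G_{n,z}\to G_z$ and $G_{n,z}^*\to G_z^*$ strongly. Consequently $[J,G_{n,z}]\to[J,G_z]$ boundedly in $\Ll^2$, and both sides of the formula converge as distributions.
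\hfill $\Box$

\subsection{Complex momenta}\label{sec-deform}

To estimate $\Delta u$, we replace $D$ approximately by $D-\imath\gamma$. Fix a real even $\varphi_0\in C_c^\infty(-1,1)$ of integral $1$, and put $\varphi=\varphi_0+\imath\varphi_0'$ and $\tilde\varphi(s)=-((s+\imath)\varphi(s))'$. Then
\begin{equation}\label{moments}
\int\varphi=1,\qquad\int s\,\varphi=-\imath,\qquad\int\tilde\varphi=\int s\,\tilde\varphi=0 .
\end{equation}
For $0<\gamma\leq1$ define
$$
W_\gamma=\int\varphi(s)(\tau_{\gamma s}W-W)\,ds,\qquad
\Ee_\gamma=\frac1\gamma\int\tilde\varphi(s)(\tau_{\gamma s}W-W)\,ds,
$$
so that $\|\Ee_\gamma\|_2\leq C\omega(\gamma)/\gamma$. Three nonnegative continuous functions on $\CM_+$ will be needed:
$$
p(z)=y\int_{-1}^1\|(\tau_tW-W)R_z\|_2^2\,\frac{dt}{t^2},\qquad\rho(z)=\|K_z\|_2^2+p(z),
$$
$$
f(z)=\int_0^1\frac{\|\Ee_\gamma R_{z+\imath c_1\gamma}\|_2}{(y+c_1\gamma)^2}\,d\gamma .
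$$

\begin{lemma}\label{lem-aux}
The function $p$ is harmonic, and
\begin{align}
&\rho(z)\leq C\epsilon(W)^2(y^{-2}+y^{-1}),\label{rhobound}\\
&\rho(\zeta)\leq21\,\rho(z)\qquad\mbox{if }|z-\zeta|\leq\tfrac12\im\zeta,\label{Harnack}\\
&\int_0^\infty y\,\|f(\cdot+\imath y)\|_{L^2(\RM)}\,dy\leq C\epsilon(W).\label{fbound}
\end{align}
\end{lemma}

\noindent {\bf Proof.} As $\omega$ is nondecreasing and bounded by $2\|W\|_2$, one has $\omega(t)\leq C\epsilon(W)t^{1/2}$. Hence the nonnegative operator $Q=\int_{-1}^1(\tau_tW-W)^2t^{-2}dt$ satisfies $\Tr Q\leq C\epsilon(W)^2$. Now $p(z)=\im\Tr(QR_z)$ is harmonic, and \eqref{rhobound} follows from $\|R_z\|\leq1/y$. Under the condition in \eqref{Harnack}, $\|(\Hs-z)R_\zeta\|\leq\frac32$ and $\im\zeta\leq2y$. Thus $\|K_\zeta\|_2\leq\frac92\|K_z\|_2$ and $p(\zeta)\leq\frac92p(z)$, which gives \eqref{Harnack}. Finally, the spectral theorem yields $\int_\RM\|\Ee_\gamma R_{E+\imath\eta}\|_2^2\,dE=\pi\eta^{-1}\|\Ee_\gamma\|_2^2$. By Minkowski's inequality, the l.h.s.\ of \eqref{fbound} is at most
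$$
C\int_0^1\frac{\omega(\gamma)}{\gamma}\int_0^\infty\frac{y\,dy}{(y+c_1\gamma)^{5/2}}\,d\gamma\leq C\int_0^1\omega(\gamma)\gamma^{-3/2}d\gamma\leq C\epsilon(W),
$$
as required.
\hfill $\Box$

\begin{proposi}\label{prop-key}
There are $\delta\in(0,\frac1{2N}]$ and $C_1$, depending only on $h$, with the following property. If $z=E+\imath y$ and $\rho(E+\imath\eta)\leq\delta^2$ for all $\eta\geq y$, then
$$
\big|\Tr\big([J,G_z]^2\big)\big|\leq C_1\big(y^{-3/2}+f(z)\big).
$$
\end{proposi}

\noindent {\bf Proof.} Let $\Bb$ be the Banach space of bounded operators $Z$ with finite norm $\|Z\|+\|[J,Z]\|_2$. The map $t\mapsto\tau_t\Hs-\Hs=h(D+t)-h(D)+\tau_tW-W$ is continuous into $\Bb$. Set
$$
B_\gamma=A_z+\int\varphi(s)(\tau_{\gamma s}\Hs-\Hs)\,ds,\qquad0\leq\gamma\leq1 .
$$
Then $B_\gamma-A_z\to0$ in $\Bb$ as $\gamma\to0$. For $\gamma>0$,
$$
\tau_tB_\gamma=A_z+\frac1\gamma\int\varphi\Big(\frac{s-t}{\gamma}\Big)(\tau_s\Hs-\Hs)\,ds
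$$
is a smooth function of $(t,\gamma)$ with values in $A_z+\Bb$. Differentiation gives
\begin{equation}\label{dbar}
(\partial_\gamma+\imath\partial_t)\tau_tB_\gamma\big|_{t=0}=\Ee^0_\gamma+\Ee_\gamma,\qquad
\Ee_\gamma^0=\frac1\gamma\int\tilde\varphi(s)\big(h(D+\gamma s)-h(D)\big)ds .
\end{equation}
The operator $\Ee^0_\gamma$ commutes with $J$, and $\|\Ee_\gamma^0\|\leq C\gamma$ by \eqref{moments} and Taylor's formula.

\vspace{.1cm}

Let us show that $B_\gamma$ is invertible. Put $\eta=y+c_1\gamma\geq\gamma$ and $\zeta=E+\imath\eta$. By \eqref{moments},
$$
B_\gamma-A_\zeta=\imath\gamma\big(c_1J-h'(D)\big)+r_\gamma+W_\gamma,\qquad\|r_\gamma\|\leq C\gamma^2,\quad[J,r_\gamma]=0 .
$$
With $\theta=c_0/c_1$, the first term has norm at most $\gamma(c_1-c_0)\leq(1-\theta)\eta$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{Wgamma}
\|W_\gamma R_\zeta\|_2+\|W_\gamma^*R_\zeta\|_2\leq\frac C\gamma\int_{-\gamma}^\gamma\|(\tau_tW-W)R_\zeta\|_2\,dt\leq C\Big(\frac{\gamma\,p(\zeta)}{\eta}\Big)^{1/2}\leq C\delta .
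\end{equation}
Since $\|K_\zeta\|\leq\delta$, it follows from \eqref{Gbound} that $(B_\gamma-A_\zeta)G_\zeta$ and $(B_\gamma-A_\zeta)^*G_\zeta^*$ have norm at most
$$
(1-\theta+C\gamma+C\delta)(1-\delta)^{-1/2}.
$$
Fix $\delta\leq\frac1{2N}$ and $\gamma_0\leq1$ so small that this is at most $1-\theta/2$ for $\gamma\leq\gamma_0$. For these $\gamma$ a Neumann series shows that $F_\gamma=B_\gamma^{-1}$ exists, with
\begin{equation}\label{Fbound}
\|(\Hs-\zeta)F_\gamma\|+\|(\Hs-\zeta)F_\gamma^*\|\leq C,\qquad\|F_\gamma\|\leq C/\eta .
\end{equation}
Moreover $[J,F_\gamma]=-F_\gamma[J,W+W_\gamma]F_\gamma$, so \eqref{Wgamma} and \eqref{Fbound} give
\begin{equation}\label{JF}
\|[J,F_\gamma]\|_2\leq C\|R_\zeta^*[J,W+W_\gamma]R_\zeta\|_2\leq C/\eta .
\end{equation}

\vspace{.1cm}

Now consider $\Psi(B)=\Tr([J,B^{-1}]^2)$. Because $[J,B^{-1}]=-B^{-1}[J,B]B^{-1}$, this function is holomorphic on the open set of invertible elements of $A_z+\Bb$. Its derivative at $B_\gamma$ is the complex linear map
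$$
Z\mapsto-2\Tr\big([J,F_\gamma]\,[J,F_\gamma ZF_\gamma]\big).
$$
The unitary $e^{\imath tX}$ commutes with $J$, so $\Psi(\tau_tB_\gamma)$ does not depend on $t$. Together with \eqref{dbar}, this implies
$$
\frac{d}{d\gamma}\Psi(B_\gamma)=-2\Tr\big([J,F_\gamma]\,[J,F_\gamma(\Ee^0_\gamma+\Ee_\gamma)F_\gamma]\big).
$$
By \eqref{Fbound}, \eqref{JF} and $[J,\Ee^0_\gamma]=0$,
$$
\|[J,F_\gamma\Ee_\gamma^0F_\gamma]\|_2\leq C\gamma\eta^{-2},\qquad
\|[J,F_\gamma\Ee_\gamma F_\gamma]\|_2\leq C\eta^{-1}\|\Ee_\gamma R_\zeta\|_2 .
$$
Integrating from $0$ to $\gamma_0$ and using \eqref{JF} also at $\gamma_0$, one finds
$$
|\Psi(A_z)|\leq\frac{C}{(y+c_1\gamma_0)^2}+C\int_0^{\gamma_0}\frac{\gamma\,d\gamma}{(y+c_1\gamma)^3}+Cf(z).
$$
The first two terms are bounded by $C\min(y^{-1},y^{-2})\leq Cy^{-3/2}$.
\hfill $\Box$

\subsection{Energies with small reflection}

From now on $\delta$ is the number in Proposition~\ref{prop-key}. Open discs are denoted by $\DM(\zeta,r)$, and $\nu_\Omega^z$ is the harmonic measure of a domain $\Omega$ with pole $z$.

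\begin{proposi}\label{prop-small}
For every bounded interval $I$ there is $C_I$, depending only on $h$ and $I$, such that
$$
\Big|\Big\{E\in I:\ \sup_{y>0}\|K_{E+\imath y}\|>\delta\Big\}\Big|\leq C_I\,\epsilon(W)^{1/4}.
$$
\end{proposi}

\noindent {\bf Proof.} One may assume that $\epsilon=\epsilon(W)$ is small and that $\Xi=\{\zeta\in\CM_+:\rho(\zeta)\geq\delta^2\}$ is not empty. By \eqref{rhobound}, $\im\zeta\leq C\epsilon$ on $\Xi$. Define
$$
\beta(E)=\sup_{\zeta\in\Xi}\big(\im\zeta-|E-\re\zeta|\big)_+,\qquad\Omega=\{E+\imath y:y>\beta(E)\},\qquad S=\{\beta>0\}.
$$
The function $\beta$ is $1$-Lipschitz and bounded by $C\epsilon$. The set to be estimated is contained in $S$. The domain $\Omega$ is disjoint from $\Xi$ and contains the vertical ray above each of its points. Propositions~\ref{prop-Lap} and \ref{prop-key} thus give $\Delta u\leq C_1(y^{-3/2}+f)$ on $\Omega$.

Let $v$ be the Green potential of $f$ in $\CM_+$:
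$$
v(z)=\frac1{2\pi}\int_{\CM_+}\log\Big|\frac{z-\overline\zeta}{z-\zeta}\Big|\,f(\zeta)\,d^2\zeta .
$$
The integral of its kernel over $\re z$ is $\min(y,\im\zeta)$. By Young's inequality and \eqref{fbound},
\begin{equation}\label{vbound}
\|v(\cdot+\imath y)\|_{L^2(\RM)}\leq C\epsilon\qquad\mbox{for all }y>0 .
\end{equation}
In particular $v\not\equiv\infty$, so $v$ is continuous and $\Delta v=-f$. As $\Delta(4\sqrt y)=-y^{-3/2}$, the function
$$
U=u+p+C_1(4\sqrt y+v)
$$
is superharmonic on $\Omega$. By \eqref{ucomp}, $U\geq\rho/4\geq0$ there.

\vspace{.1cm}

Let $E\in S$. The supremum defining $\beta(E)$ is attained at some $\zeta\in\Xi$, by compactness. Since $\im\zeta\leq\beta(\re\zeta)\leq\beta(E)+|E-\re\zeta|=\im\zeta$, this $\zeta$ lies on $\partial\Omega$. Also $|E+\imath\beta(E)-\zeta|<2\im\zeta$. By the $5r$-covering lemma, there are countably many $\zeta_l\in\Xi\cap\partial\Omega$ such that the discs $\DM(\zeta_l,2\im\zeta_l)$ are disjoint and the discs $\DM(\zeta_l,10\im\zeta_l)$ cover $\partial\Omega\setminus\RM$. By \eqref{Harnack}, $U\geq\delta^2/84$ on $\Omega\cap\DM(\zeta_l,\frac12\im\zeta_l)$.

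Take any $z$ with $\im z=\sqrt\epsilon$, which is much larger than all $\im\zeta_l$. The minimum principle and five applications of Theorem~\ref{doubling} show that
$$
U(z)\geq\frac{\delta^2}{84}\sum_l\nu^z_\Omega\big(\DM(\zeta_l,\tfrac12\im\zeta_l)\big)\geq c\,\nu_\Omega^z(\partial\Omega\setminus\RM).
$$
Harmonic measure increases with the domain, whence
$$
\nu_\Omega^z(\partial\Omega\setminus\RM)=1-\nu^z_\Omega(\RM\setminus S)\geq1-\nu^z_{\CM_+}(\RM\setminus S)=\nu^z_{\CM_+}(S).
$$
On the other hand, $U(z)\leq C(\epsilon^{1/4}+v(z))$ by \eqref{ucomp} and \eqref{rhobound}. Therefore
$$
\nu^z_{\CM_+}(S)\leq C\big(\epsilon^{1/4}+v(z)\big).
$$
Integrate over $\re z\in I+[-1,1]$. The l.h.s.\ gives at least $\frac12|S\cap I|$, and by \eqref{vbound} the r.h.s.\ gives at most a constant times $\epsilon^{1/4}$.
\hfill $\Box$

\section{Open channels}\label{sec-open}

Let $\Lambda$ be a smooth nondecreasing function with $\Lambda(x)=\pm\frac12$ for $\pm x\geq1$, viewed as a multiplication operator. The current through the origin is
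$$
\Theta=\imath[\Hs,\Lambda]=J\Lambda'(X)+\Theta',\qquad\Theta'=\imath[q(D),\Lambda]+\imath[W,\Lambda].
$$
The first commutator in $\Theta'$ has a Schwartz kernel and the second is covered by Lemma~\ref{lem-W}, so $\Theta'\in\Ll^1$. Setting $Z\psi=(\sqrt{\Lambda'}\,\psi,|\Theta'|^{1/2}\psi)$ and $\Sigma=J\oplus{\rm sgn}\,\Theta'$, one obtains from \eqref{HS} that
\begin{equation}\label{factor}
\Theta=Z^*\Sigma Z,\qquad ZR_z\in\Ll^2 .
\end{equation}

\begin{proposi}\label{prop-wind}
If $\|K_z\|<1$, then $2y\Tr(JG_z\Theta G_z^*)=N$.
\end{proposi}

\noindent {\bf Proof.} The bounded invertible operators $\Uu$ with $[\Uu,\Lambda]\in\Ll^1$ form a group. By cyclicity of the trace, $\Wind(\Uu)=\Tr(\Uu^{-1}[\Uu,\Lambda])$ is additive under products. Dropping the index $z$, consider
$$
\Uu=AG^*=\one-2\imath yJG^*,\qquad\Uu^{-1}=A^*G .
$$
Then $[\Uu,\Lambda]=2yJG^*\Theta G^*$, which is trace class by \eqref{Gbound} and \eqref{factor}. Both $GJG^*$ and $G^*JG$ equal $(G-G^*)/(2\imath y)$, so that $\Uu^{-1}JG^*=JG$. Hence
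$$
\Wind(\Uu)=2y\Tr(JG\Theta G^*).
$$

Let $\Uu_0$ and $G_0$ be the same objects for $W=0$. In momentum space, $\imath[\Hs_0,\Lambda]$ has the continuous kernel
$$
\frac{h(k)-h(k')}{2\pi(k-k')}\int e^{-\imath(k-k')x}\Lambda'(x)\,dx ,
$$
with diagonal $h'(k)/2\pi$. Therefore
$$
\Wind(\Uu_0)=\frac y\pi\sum_{a=1}^N\int_\RM\frac{|h_a'(k)|\,dk}{(h_a(k)-E)^2+y^2}=N .
$$

Since $\Uu-\Uu_0=2\imath yJG^*WG_0^*$, one has $\Uu\Uu_0^{-1}=\one+\Gamma$ with $\Gamma\in\Ll^2$ and $[\Gamma,\Lambda]\in\Ll^1$. It remains to see that $\Wind(\one+\Gamma)=0$. By the Weyl--von Neumann theorem, $\Lambda=\Lambda_1+\Lambda_2$ with $\Lambda_1$ diagonal in some orthonormal basis and $\Lambda_2\in\Ll^2$. For $l\geq1$, the commutator $[\Gamma^l,\Lambda_2]$ is trace class with trace $0$. Then $[\Gamma^l,\Lambda_1]$ is trace class too, and its diagonal vanishes. Thus
$$
l\Tr(\Gamma^{l-1}[\Gamma,\Lambda])=\Tr[\Gamma^l,\Lambda]=0 .
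$$
The function $\lambda\mapsto\Tr((\one+\lambda\Gamma)^{-1}[\Gamma,\Lambda])$ is holomorphic off a discrete subset of $\CM$, and all its Taylor coefficients at $0$ vanish. So it vanishes at $\lambda=1$.
\hfill $\Box$

\begin{proposi}\label{prop-lower}
One has $m_\Hs(E)\geq N$ for almost every $E$ with $\sup_{y>0}\|K_{E+\imath y}\|\leq\delta$.
\end{proposi}

\noindent {\bf Proof.} For such $E$, Proposition~\ref{prop-wind} and \eqref{Gbound} give
\begin{equation}\label{lowtrace}
\|yR_z\Theta R_z^*\|_1\geq\tfrac12(1-\delta)N\qquad\mbox{for all }y>0 .
\end{equation}
The operator norm of $yR_z\Theta R_z^*$ is at most $\frac12$. Indeed, $\|\Lambda\|=\frac12$, so for $\psi=R_z^*\xi$
$$
|\langle\psi,\Theta\psi\rangle|\leq\|(\Hs-E)\psi\|\,\|\psi\|\leq\frac{\|(\Hs-E)\psi\|^2+y^2\|\psi\|^2}{2y}=\frac{\|\xi\|^2}{2y}.
$$
Let $Z_y=\sqrt y\,R_zZ^*$. By Theorem~\ref{boundary}, for almost every $E$ the operators $Z_y^*Z_y$ converge in $\Ll^1$ as $y\to0$, and the projection $\Pi$ onto the closed range of the limit has rank at most $m_\Hs(E)$. Then $\|Z_y\|_2$ stays bounded and $\|Z_y(\one-\Pi)\|_2\to0$. Consequently $yR_z\Theta R_z^*=Z_y\Sigma Z_y^*$ differs by $o(1)$ in trace norm from $Z_y\Pi\Sigma\Pi Z_y^*$. The latter has rank at most $m_\Hs(E)$ and norm at most $\frac12+o(1)$. Comparing with \eqref{lowtrace} gives $m_\Hs(E)\geq(1-\delta)N\geq N-\frac12$.
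\hfill $\Box$

\begin{proposi}\label{prop-upper}
One has $m_\Hs\leq N$ almost everywhere.
\end{proposi}

\noindent {\bf Proof.} Fix $z\in\CM_+$ and a real $\chi\in C_c^\infty(\RM)$ with $\chi(0)=1$ and $\|\chi'\|_{L^1}=2$. Put $\chi_n(x)=\chi(x/n)$ and $\Theta_n=R_z^*\,\imath[\Hs,\chi_n]R_z$. Let us first show that
\begin{equation}\label{uptrace}
\limsup_{n\to\infty}\|\Theta_n\|_1\leq N/y .
\end{equation}
Let $R^0=(\Hs_0-z)^{-1}$, $\Theta_n^0=(R^0)^*\imath[\Hs_0,\chi_n]R^0$ and $\alpha=|h'|^{1/2}$. For $g\in C_c^\infty$, write $g(k)=\int\tilde g(t)e^{\imath tk}dt$. Then, for bounded scalar $\phi$,
\begin{equation}\label{comm}
[g(D),\phi(X)]=\int\tilde g(t)\big(\phi(X+t)-\phi(X)\big)e^{\imath tD}dt .
\end{equation}
Apply this to $(g,\phi)=(q,\chi_n)$ and to $(g,\phi)=(\alpha-\one,\chi_n')$, and note that
$$
\|\chi_n(\cdot+t)-\chi_n-t\chi_n'\|_{L^1}\leq Ct^2/n,\qquad\|\chi_n'(\cdot+t)-\chi_n'\|_{L^1}\leq C|t|/n .
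$$
By \eqref{HS} it follows that, up to errors of trace norm $O(1/n)$, the operator $\Theta_n^0$ equals $(R^0)^*\chi_n'(X)h'(D)R^0$, and this in turn equals $J(R^0)^*\alpha(D)\chi_n'(X)\alpha(D)R^0$. Using \eqref{HS} once more,
$$
\limsup_{n\to\infty}\|\Theta_n^0\|_1\leq\frac1\pi\sum_{a=1}^N\int_\RM\frac{|h_a'(k)|\,dk}{|h_a(k)-z|^2}=\frac Ny .
$$
Formula \eqref{comm} also gives $\|\Theta_n^0\|=O(1/n)$, hence $\|\Theta_n^0\|_2\to0$. Since $R_z=R^0(\one-WR_z)$ with $W\in\Ll^2$, and $\|[W,\chi_n]\|_1\to0$ by Lemma~\ref{lem-W}, one concludes that $\|\Theta_n-\Theta_n^0\|_1\to0$. This proves \eqref{uptrace}.

\vspace{.1cm}

Represent the a.c.\ part of $\Hs$ as multiplication by the variable on $\bigoplus_{a\geq1}L^2(\{m_\Hs\geq a\})$. For $a\leq r$, let $\xi_a$ be the indicator function of $[-r,r]$ in the $a$th summand, and $\xi_a(t)=e^{-\imath t\Hs}\xi_a$. By Plancherel's theorem, $\sum_a\int|\langle\psi,\xi_a(t)\rangle|^2dt\leq2\pi\|\psi\|^2$ for all $\psi$. Expanding $\Theta_n$ in eigenvectors therefore gives
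$$
\sum_{a\leq r}\int_\RM|\langle\xi_a(t),\Theta_n\xi_a(t)\rangle|\,dt\leq2\pi\|\Theta_n\|_1 .
$$
Now $\langle\xi_a(t),\Theta_n\xi_a(t)\rangle$ is the derivative of $\langle R_z\xi_a(t),\chi_nR_z\xi_a(t)\rangle$. The latter tends to $0$ as $t\to\pm\infty$, because $\chi_nR_z$ is compact. Hence $\sum_{a\leq r}\langle R_z\xi_a,\chi_nR_z\xi_a\rangle\leq\pi\|\Theta_n\|_1$. Letting $n\to\infty$ and then $r\to\infty$ leads to
$$
\frac y\pi\int_\RM\frac{m_\Hs(E')}{|E'-z|^2}\,dE'\leq N .
$$
As $z$ is arbitrary, the claim follows by taking boundary values of this Poisson integral.
\hfill $\Box$

\begin{theo}\label{theo-chiral}
Every chiral system with $N$ channels satisfies $m_\Hs=N$ almost everywhere on $\RM$.
\end{theo}

\noindent {\bf Proof.} Take $W'$ as in Lemma~\ref{lem-W}(i). By Theorem~\ref{Pearson}, $m_\Hs=m_{\Hs_0+W'}$ almost everywhere. Propositions~\ref{prop-small} and \ref{prop-lower}, applied to $\Hs_0+W'$, show that $|\{m_\Hs<N\}\cap I|\leq C_I\epsilon(W')^{1/4}$ for each bounded interval $I$. The r.h.s.\ can be made arbitrarily small. Proposition~\ref{prop-upper} gives the opposite inequality.
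\hfill $\Box$

\section{Closed channels}\label{sec-closed}

The following lemma says that the multiplicity on an interval depends only on the compression of the perturbation to the corresponding spectral subspace of $H_0$.

\begin{lemma}\label{lem-closed}
Let $H_0$ be self-adjoint and $H_l=H_0+V^{(l)}$, $l=1,2$, with bounded self-adjoint $V^{(l)}$. Suppose that
\begin{equation}\label{hyp}
V^{(l)}\phi(H_0)\in\Ll^2,\qquad\phi(H_l)-\phi(H_0)\in\Ll^2\qquad\mbox{for all }\phi\in C_c^\infty(\RM).
\end{equation}
If $1_I(H_0)(V^{(1)}-V^{(2)})1_I(H_0)=0$ for an open interval $I$, then $m_{H_1}=m_{H_2}$ almost everywhere on $I$.
\end{lemma}

\noindent {\bf Proof.} Let $I'\subset I$ be a compact interval, $P=1_{I'}(H_0)$, $P'=\one-1_I(H_0)$ and $Y=V^{(1)}-V^{(2)}$. Then $PY=PYP'\in\Ll^2$. On the Hilbert space of Hilbert--Schmidt operators from $\Ran P'$ to $\Ran P$, the commutator with $H_0$ is a self-adjoint operator whose spectrum has distance at least ${\rm dist}(I',\RM\setminus I)$ from $0$. So there is $S_0\in\Ll^2$ with $[H_0,S_0]=PY$, in the sense of forms on $\Dom(H_0)$. Then $S=S_0-S_0^*$ satisfies $[H_0,S]=PY+YP$. As $PYP=0$,
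$$
H_1(\one-S)-(\one-S)H_2=(\one-P)Y(\one-P)-V^{(1)}S+SV^{(2)} .
$$
Let $\phi\in C_c^\infty(\RM)$ be real and supported in $I'$. By \eqref{hyp}, the operators $V^{(l)}\phi(H_l)$ and $(\one-P)\phi(H_l)=(\one-P)(\phi(H_l)-\phi(H_0))$ are Hilbert--Schmidt. Hence $\Gamma=\phi(H_1)(\one-S)\phi(H_2)$ satisfies $H_1\Gamma-\Gamma H_2\in\Ll^1$. Moreover, $\Gamma-\phi(H_2)^2$ is compact. By Theorem~\ref{Pearson}, $e^{\imath tH_1}e^{-\imath tH_2}\phi(H_2)^2$ converges strongly on the a.c.\ subspace of $H_2$ as $t\to\infty$. Varying $\phi$ and $I'$, one obtains an isometry on the a.c.\ subspace of $H_2$ over $I$ that intertwines $H_2$ with $H_1$. Thus $m_{H_2}\leq m_{H_1}$ almost everywhere on $I$, and the roles of $H_1$ and $H_2$ can be exchanged.
\hfill $\Box$

\section{Proofs of the main theorems}\label{sec-proofs}

All Fourier transforms below are unitary, and $\sigma(k)=\frac2k\sin\frac k2$.

\vspace{.2cm}

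\noindent {\bf Proof} of Theorem~\ref{theo-main}. The symbol $\sum_nT(n)e^{-\imath kn}$ is a real analytic Hermitian matrix function. By Rellich's theorem \cite[Section~II.6]{Kat}, it has real analytic eigenvalues $\lambda_j(k)$ and orthonormal eigenvectors $e_j(k)$ for $k\in\RM$, $j=1,\dots,L$. The numbers $\lambda_j(\pm\pi)$ and the critical values of the $\lambda_j$ on $[-\pi,\pi]$ form a finite set. It suffices to prove the claim on a bounded open interval $I$ whose closure avoids this set.

The pairs $(j,k)$ with $k\in(-\pi,\pi)$ and $\lambda_j(k)\in I$ form a finite disjoint union of sets $\{j_a\}\times I_a$, $a=1,\dots,N$. Here $I_a$ is an interval that $\lambda_{j_a}$ maps onto $I$, and $\lambda_{j_a}'\neq0$ on $\overline{I_a}\subset(-\pi,\pi)$. In particular, $m_{H_0}=N$ on $I$. Let $g\in C_c^\infty(I)$ be real and equal to $1$ on an open interval $I'$, and set
$$
\widetilde H=H_0+g(H_0)Vg(H_0).
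$$
Both perturbations are Hilbert--Schmidt, so \eqref{hyp} holds by Theorem~\ref{BS}. By Lemma~\ref{lem-closed}, $m_{H_0+V}=m_{\widetilde H}$ almost everywhere on $I'$. As $I'$ can be any open interval with closure in $I$, it remains to prove that $m_{\widetilde H}=N$ almost everywhere on $I$. If $N=0$, then $\widetilde H=H_0$, so let $N\geq1$.

Extend $\lambda_{j_a}|_{I_a}$ to a smooth function $h_a$ on $\RM$ with nowhere vanishing derivative and with $h_a(k)=\pm k$ for large $|k|$, the sign being that of $h'_a$. This defines $\Hs_0$ as in Definition~\ref{def-chiral}(a), and $h_a^{-1}(I)=I_a$. The formula
\begin{equation}\label{Phi}
\widehat{(\Phi\psi)_a}(k)=1_{I_a}(k)\,\langle e_{j_a}(k),\hat\psi(k)\rangle
\end{equation}
defines a partial isometry $\Phi$ with initial space $\Ran1_I(H_0)$ and final space $\Ran1_I(\Hs_0)$, and $\Phi H_0=\Hs_0\Phi$. Put
$$
W=\Phi\,g(H_0)Vg(H_0)\,\Phi^*,\qquad\Hs=\Hs_0+W .
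$$
The two spaces reduce $\widetilde H$ and $\Hs$ respectively, and the restrictions are unitarily equivalent via $\Phi$. On the orthogonal complements these operators coincide with $H_0$ and $\Hs_0$, and give no spectral weight to $I$. Hence $m_{\widetilde H}=m_\Hs$ almost everywhere on $I$.

Let us check Definition~\ref{def-chiral}(b). Let $\iota:\ell^2(\ZM,\CM^L)\to L^2(\RM,\CM^L)$ be the isometry $\iota\psi=\sum_n\psi(n)1_{[n-1/2,n+1/2)}$, so that $\widehat{\iota\psi}=\sigma\hat\psi$. Then $\Phi g(H_0)=b(D)\iota$, where the $a$th row of $b(k)$ is
$$
1_{I_a}(k)\,g(\lambda_{j_a}(k))\,\sigma(k)^{-1}e_{j_a}(k)^* .
$$
This function is smooth and compactly supported. So $W=b(D)Yb(D)^*$ with $Y=\iota V\iota^*$. The kernel of $Y$ equals $V(n,m)$ on the unit square centered at $(n,m)$, whence $\|Y\|_*\leq C\|V\|_*$. Theorem~\ref{theo-chiral} now gives $m_\Hs=N$.
\hfill $\Box$

\vspace{.2cm}

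\noindent {\bf Proof} of Theorem~\ref{theo-sharp}. For (i), the Cauchy--Schwarz inequality gives
$$
\|V\|_*^2\leq\|V\|_w^2\sum_{j\geq0}\frac{2^j}{w(2^j-1)} .
$$
The series converges by Cauchy's condensation test, so Theorem~\ref{theo-main} applies.

\vspace{.1cm}

For (ii), we first build one perfect mirror. Fold the line by setting $\Psi(x)=(\psi(x),\psi(-1-x))^T$ for $x\geq0$. Then $H_0\Psi(x)=\Psi(x+1)+\Psi(x-1)$, with the convention $\Psi(-1)=\sigma_1\Psi(0)$, where $\sigma_1$ exchanges the two components. Thus $H_0$ commutes with $\sigma_1$ acting at each $x$. Choose angles with $\theta_0=0$ and $\theta_x=\frac\pi4$ for $x\geq r$, and define
$$
(O\Psi)(x)=\begin{pmatrix}\cos\theta_x&\sin\theta_x\\-\sin\theta_x&\cos\theta_x\end{pmatrix}\Psi(x),\qquad
V=OH_0O^*-H_0,\qquad P=O\,\frac{\one+\sigma_1}{2}\,O^* .
$$
The projection $P$ commutes with $H_0+V$. In the original coordinates, it is the identity on the sites $n\geq r$ and zero on the sites $n\leq-r-1$. The real symmetric matrix $V$ acts within the interval $[-r-1,r]$. As $\theta_0=0$, its only nonzero blocks connect levels $x$ and $x+1$ with $x<r$. Such a block involves sites at distance at most $2x+2$, and its squared Hilbert--Schmidt norm is at most $2(\theta_{x+1}-\theta_x)^2$. With
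$$
s_r=\sum_{x=0}^{r-1}\frac1{w(2x+2)},\qquad\theta_{x+1}-\theta_x=\frac{\pi}{4\,s_r\,w(2x+2)}\quad(0\leq x<r),
$$
one gets
$$
\|V\|_w^2\leq4\sum_{x=0}^{r-1}w(2x+2)(\theta_{x+1}-\theta_x)^2=\frac{\pi^2}{4s_r}.
$$
This tends to $0$ as $r\to\infty$, because $w$ is nondecreasing and $\sum_n1/w(n)=\infty$.

Given $\varepsilon>0$, take translates $(V^{(j)},P^{(j)})$, $j\in\ZM$, of such mirrors with $\|V^{(j)}\|_w^2\leq\varepsilon2^{-|j|}$, placed so that their intervals are disjoint and ordered from left to right. Then $V=\sum_jV^{(j)}$ satisfies $\|V\|_w^2\leq3\varepsilon$. On the interval of any other mirror, $P^{(j)}$ is zero or the identity. Therefore $P^{(j)}$ commutes with $H_0+V$. The projections $P^{(j)}-P^{(j+1)}$ are mutually orthogonal, each is supported on finitely many sites, and they add up to $\one$. Diagonalizing $H_0+V$ on their ranges yields the required basis.
\hfill $\Box$

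\vspace{.2cm}

\noindent {\bf Proof} of Theorem~\ref{theo-guide}. Let $H=H_0+V$. By the Feynman--Kac formula, the kernels of $e^{-tH_0}$ and $e^{-tH}$ are bounded by $e^{t\|V\|_\infty}$ times the heat kernel of $\RM^{d+1}$. So $Ve^{-tH_0}$ and $Ve^{-tH}$ are bounded in $\Ll^2$ for $t\in[\frac12,1]$, and Duhamel's formula gives $e^{-H}-e^{-H_0}\in\Ll^2$. With Theorem~\ref{BS}, this proves \eqref{hyp} for $V$. For $g\in C_c^\infty(\RM)$ real, $g(H_0)Vg(H_0)$ is Hilbert--Schmidt and hence satisfies \eqref{hyp} too.

After a Fourier transform along $\RM$, the bands of $H_0$ are $\lambda_j(k)=k^2+\mu_j$, $k\in\RM$. The eigenvectors are the Dirichlet eigenfunctions $e_j$ of $\Oo$, which are bounded. Let $I$ be a bounded open interval whose closure contains no $\mu_j$, and let $L$ be the number of $\mu_j$ below $I$. The construction in the proof of Theorem~\ref{theo-main}, including \eqref{Phi}, now applies with $N=2L$. Only Definition~\ref{def-chiral}(b) needs a new verification. One has
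$$
W=b_0(D)\,{\bf V}(X)\,b_0(D)^*,\qquad{\bf V}_{jl}(x)=\langle e_j,V(x,\cdot)e_l\rangle_{L^2(\Oo)},\quad j,l\leq L,
$$
with $b_0\in C_c^\infty(\RM,\CM^{N\times L})$ and ${\bf V}\in L^2(\RM,\CM^{L\times L})$. Choose $r>0$ so small that $\sigma(rk)\neq0$ on the support of $b_0$, and set $b(k)=b_0(k)/\sigma(rk)$ and $Y=\sigma(rD){\bf V}(X)\sigma(rD)$. Then $W=b(D)Yb(D)^*$. The operator $Y$ is Hilbert--Schmidt by \eqref{HS}, and its kernel vanishes for $|x-x'|>r$. Hence $\|Y\|_*<\infty$, and Theorem~\ref{theo-chiral} gives $m_H=2L$ almost everywhere on $I$.
\hfill $\Box$

\appendix

\section{Appendix}

The following known results are used above. All operators $H,H_1,H_2$ are self-adjoint on a separable Hilbert space.

\begin{theo}[Pearson and Kato--Rosenblum, Chapter~6 in \cite{Yaf}]\label{Pearson}
If $\Gamma$ is bounded and $H_1\Gamma-\Gamma H_2\in\Ll^1$, then $e^{\imath tH_1}\Gamma e^{-\imath tH_2}$ converges strongly on the a.c.\ subspace of $H_2$ as $t\to\pm\infty$. If $H_1-H_2\in\Ll^1$, then $m_{H_1}=m_{H_2}$ almost everywhere.
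\end{theo}

\begin{theo}[Birman--Entina, Chapters~6 and 7 in \cite{Yaf}]\label{boundary}
Let $Z$ be bounded with $Z(H-\imath)^{-1}\in\Ll^2$. For almost every $E$, the operator $yZ((H-E)^2+y^2)^{-1}Z^*$ converges in trace norm as $y\downarrow0$. The limit is $\pi$ times the density of the operator-valued measure $I\mapsto Z1_I(H)Z^*$, and its rank is at most $m_H(E)$.
\end{theo}

This is usually stated for $Z\in\Ll^2$. The version above follows by passing to $Z1_I(H)$ for bounded intervals $I$. The rank bound holds because the density factors through the fiber over $E$ of the spectral representation of the a.c.\ part.

\begin{theo}[Birman--Solomyak \cite{BSo}]\label{BS}
If $H_1-H_2\in\Ll^2$ and $\phi$ is Lipschitz, then $\phi(H_1)-\phi(H_2)\in\Ll^2$.
\end{theo}

\begin{theo}[Doubling of harmonic measure \cite{CFMS,JK}]\label{doubling}
There is an absolute constant $C_0$ such that, for every domain $\Omega\subset\CM$ above the graph of a $1$-Lipschitz function,
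$$
\nu^z_\Omega(\DM(\zeta,2r))\leq C_0\,\nu_\Omega^z(\DM(\zeta,r))
$$
whenever $\zeta\in\partial\Omega$, $r>0$, $z\in\Omega$ and $|z-\zeta|\geq C_0r$.
\end{theo}

\begin{thebibliography}{99}

\bibitem{ABG} W.~O.~Amrein, A.~Boutet de Monvel, V.~Georgescu, {\sl $C_0$-groups, commutator methods and spectral theory of $N$-body Hamiltonians}, (Birkh\"auser, Basel, 1996).

\bibitem{BFNS} M.~Ballesteros, G.~Franco C\'ordova, I.~Naumkin, H.~Schulz-Baldes, {\sl Levinson theorem for discrete Schr\"odinger operators on the line with matrix potentials having a first moment}, arXiv preprint (2022).

\bibitem{BY} S.~Becker, M.~Yang, {\sl Lenses make many points: Pure point spectrum disproves Simon's $L^2$ conjecture}, arXiv:2610.31637 (2026).

\bibitem{BST} B.~Berm\'udez-C\'ardenas, C.~Sadel, A.~Taarabt, {\sl Multiplicity criteria for the absolutely continuous spectrum of finite hopping Hermitian operators}, arXiv:2611.24407 (2026).

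\bibitem{BD} R.~Bessonov, S.~Denisov, {\sl A spectral Szeg\H{o} theorem on the real line}, Adv. Math. {\bf 359}, 106851 (2020).

\bibitem{BSo} M.~Sh.~Birman, M.~Solomyak, {\sl Double operator integrals in a Hilbert space}, Integr. Equ. Oper. Theory {\bf 47}, 131-168 (2003).

\bibitem{CFMS} L.~Caffarelli, E.~Fabes, S.~Mortola, S.~Salsa, {\sl Boundary behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana Univ. Math. J. {\bf 30}, 621-640 (1981).

\bibitem{DKS} D.~Damanik, R.~Killip, B.~Simon, {\sl Perturbations of orthogonal polynomials with periodic recursion coefficients}, Ann. of Math. {\bf 171}, 1931-2010 (2010).

\bibitem{DK} P.~Deift, R.~Killip, {\sl On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Commun. Math. Phys. {\bf 203}, 341-347 (1999).

\bibitem{Den} S.~A.~Denisov, {\sl On the preservation of absolutely continuous spectrum for Schr\"odinger operators}, J. Funct. Anal. {\bf 231}, 143-156 (2006).

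\bibitem{Den2} S.~A.~Denisov, {\sl Spatial asymptotics of Green's function and applications}, preprint.

\bibitem{FHS} R.~Froese, D.~Hasler, W.~Spitzer, {\sl On the AC spectrum of one-dimensional random Schr\"odinger operators with matrix-valued potentials}, Math. Phys. Anal. Geom. {\bf 13}, 219-233 (2010).

\bibitem{GPS} F.~Gesztesy, A.~Pushnitski, B.~Simon, {\sl On the Koplienko spectral shift function, I. Basics}, J. Math. Phys. Anal. Geom. {\bf 4}, 63-107 (2008).

\bibitem{GS} H.~Gonz\'alez, C.~Sadel, {\sl Absolutely continuous spectrum for Schr\"odinger operators with random decaying matrix potentials on the strip}, arXiv:2202.02936 (2022).

\bibitem{HH} J.~W.~Helton, R.~E.~Howe, {\sl Integral operators: commutators, traces, index and homology}, Lecture Notes in Math. {\bf 345}, 141-209 (Springer, Berlin, 1973).

\bibitem{JK} D.~S.~Jerison, C.~E.~Kenig, {\sl Boundary behavior of harmonic functions in non-tangentially accessible domains}, Adv. Math. {\bf 46}, 80-147 (1982).

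\bibitem{Kat} T.~Kato, {\sl Perturbation theory for linear operators}, second edition, (Springer, Berlin, 1976).

\bibitem{Kil} R.~Killip, {\sl Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum}, Int. Math. Res. Not. {\bf 2002}, 2029-2061 (2002).

\bibitem{KS} R.~Killip, B.~Simon, {\sl Sum rules for Jacobi matrices and their applications to spectral theory}, Ann. of Math. {\bf 158}, 253-321 (2003).

\bibitem{MV} S.~Molchanov, B.~Vainberg, {\sl Schr\"odinger operators with matrix potentials. Transition from the absolutely continuous to the singular spectrum}, J. Funct. Anal. {\bf 215}, 111-129 (2004).

\bibitem{Mou} E.~Mourre, {\sl Absence of singular continuous spectrum for certain self-adjoint operators}, Commun. Math. Phys. {\bf 78}, 391-408 (1981).

\bibitem{Put} C.~R.~Putnam, {\sl Commutation properties of Hilbert space operators and related topics}, (Springer, New York, 1967).

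\bibitem{Voi} D.~Voiculescu, {\sl Some results on norm-ideal perturbations of Hilbert space operators}, J. Operator Theory {\bf 2}, 3-37 (1979).

\bibitem{Yaf} D.~R.~Yafaev, {\sl Mathematical scattering theory: general theory}, (AMS, Providence, 1992).

\bibitem{Yud} P.~Yuditskii, {\sl Killip--Simon problem and Jacobi flow on GMP matrices}, Adv. Math. {\bf 323}, 811-865 (2018).

\end{thebibliography}
\end{document}
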